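\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{def*}{Definition}
\numberwithin{equation}{section}
\newenvironment{pr}[1]{\par\medskip\noindent{\bf Proof of #1.}\ }{\hfill\qed\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\nabla}
\newcommand{\pt}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ls}{\lesssim}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Tc}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\er}{\mathsf e}

\begin{document}
\title[Radial dynamics of a chemotaxis system in $\R^4$]{Classification of radial solutions\\ and universal infinite-time blow-up\\ for a fully parabolic chemotaxis system\\ with indirect signal production in $\R^4$}
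\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Radial solutions with finite second moment to the four dimensional fully parabolic chemotaxis system with indirect signal production and degradation are classified, with no restriction on the mass. Such a solution blows up in finite time, or is asymptotic to the heat kernel, or splits into a Gaussian and a single bubble of critical mass which collapses in infinite time. In the last case $\|u(t)\|_\infty\sim C_*t^2/(\log t)^2$, where $C_*$ is explicit and depends neither on the initial data nor on their mass. All three behaviors occur at every supercritical mass.
\end{abstract}
\maketitle

\section{Introduction}

We consider nonnegative solutions to the Cauchy problem
\begin{equation}\label{FS}
\left\{
\begin{aligned}
&\pt_tu-\Delta u+\N\cdot(u\N v)=0,&t>0,\ x\in\R^4,\\
&\pt_tv-d_1\Delta v+\lm_1v=w,&t>0,\ x\in\R^4,\\
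&\pt_tw-d_2\Delta w+\lm_2w=u,&t>0,\ x\in\R^4,\\
&(u,v,w)(0,x)=(u_0,v_0,w_0)(x),&x\in\R^4,
\end{aligned}
\right.
\end{equation}
where $d_1,d_2,\lm_1,\lm_2>0$. The mass $M:=\|u_0\|_1$ is conserved, and its critical value is
\[
M_c:=(8\pi)^2d_1d_2 .
\]
Our aim is to determine the long time behavior of all global radial solutions, whatever their mass, and to show that both finite-time and infinite-time blow-up take place for each $M>M_c$.

\medskip
The model behind \eqref{FS} is the Keller--Segel system \cite{KS}
\begin{equation}\label{KS}
\pt_tu-\Delta u+\N\cdot(u\N v)=0,\qquad \tau\pt_tv-\Delta v+\lm v=u,
\end{equation}
whose critical mass in $\R^2$ is $8\pi$. For $\tau>0$, solutions are global below this mass \cite{CC} and may blow up in finite time above it \cite{Mi}. If also $\lm>0$, bounded solutions behave like the heat kernel \cite{NSU}, and radial solutions of subcritical mass are bounded \cite{Ho}. For $\tau=\lm=0$, radial solutions with finite second moment are completely classified, see Buseghin--Collot \cite{BC}. In that case the mass alone selects the behavior. Infinite-time blow-up occurs only at the mass $8\pi$, and $\|u(t)\|_\infty$ then grows like $\log t$ \cite{BC,DDDMW,GM}.

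\medskip
When the signal is produced indirectly, as in \eqref{FS}, the critical dimension is four. On bounded domains, Fujie--Senba \cite{FS17,FS19} found the Lyapunov functional and the critical mass, and constructed unbounded solutions. Mao--Liu--Li proved that radial solutions in a ball can blow up in finite time, first in dimensions $n\ge5$ \cite{MLL25}, and recently in dimension four for any mass above $64\pi^2$ when $d_i=\lm_i=1$ \cite{MLL26}. On $\R^4$, the problem with elliptic signal equations is treated by Hosono--Ogawa \cite{HO}. For \eqref{FS} itself, Hosono--Lauren\c{c}ot \cite{HL} proved global existence for $M<M_c$ and boundedness for $M<M_c/\sqrt3$. They conjectured boundedness for all $M<M_c$ and pointed out the lack of a finite-time blow-up result. These works do not describe the global solutions of supercritical mass, and they leave open whether a global solution to \eqref{FS} can be unbounded.

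\medskip
Let $\X$ be the set of radially symmetric nonnegative triplets $(u_0,v_0,w_0)$ with $u_0\ne0$ and
\[
(1+|x|^2)u_0\in L^1(\R^4),\qquad v_0\in L^1(\R^4)\cap W^{2,2}(\R^4),\qquad w_0\in L^1(\R^4)\cap L^2(\R^4).
\]
We start from the local theory in \cite[Proposition~1.1 and Lemma~2.2]{HL}.

\begin{prop}[local well-posedness]\label{LWP}
Let $2<p<4$ and $4p/(p+4)<q<2$. For data in $\X$, problem \eqref{FS} has a unique mild solution on a maximal interval $[0,T)$. It is nonnegative, classical for $t>0$, conserves $\|u\|_1$, and depends continuously on the data in $L^1\times W^{2,2}\times L^2$. If $T<\infty$, then $\|u\|_{4/3}+\|v\|_{W^{2,p}}+\|w\|_{W^{1,q}}\to\infty$ as $t\to T$.
\end{prop}

The solution is radial by uniqueness. By standard parabolic regularity, for $0<t<T$ it belongs to $W^{k,1}(\R^4)$ for every $k$, and $u$ is positive with a finite second moment. By Duhamel's formula, a bound on $\|u\|_2$ or on $\|\N v\|_\infty$ allows the solution to be continued.

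\medskip\noindent\textbf{Main theorems.}
Let $G_t$ be the heat kernel, let $r=|x|$, and let
\[
U_\ep(x):=\frac{384\,d_1d_2\,\ep^4}{(\ep^2+r^2)^4},\qquad \ep>0,
\]
be the bubble of mass $M_c$. Denote by $K$ the fundamental solution of $(-d_1\Delta+\lm_1)(-d_2\Delta+\lm_2)$ and put
\begin{gather*}
V:=M_cK,\qquad \gamma:=\lim_{r\to0}\big(V(r)+8\log r\big),\qquad J:=\int_0^\infty e^{\gamma-V(r)}\frac{dr}{r^3},\\
\nu:=\frac{\lm_1}{d_1}+\frac{\lm_2}{d_2},\qquad \ep_*(t):=\Big(\frac{\nu J}{24}\,\frac{\log t}{t}\Big)^{1/2}.
\end{gather*}

\medskip\noindent\textbf{Classification of radial solutions.}

\begin{thm}\label{thm;class}
For $(u_0,v_0,w_0)\in\X$, exactly one of the following holds.
\begin{enumerate}
\item[(B)] $T<\infty$ and $\limsup_{t\to T}\|u(t)\|_\infty=\infty$.
\item[(D)] $T=\infty$ and $t^{2(1-1/p)}\|u(t)-MG_t\|_p\to0$ as $t\to\infty$ for all $1\le p\le\infty$.
\item[(G)] $T=\infty$, $M>M_c$, and, as $t\to\infty$,
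\[
\big\|u(t)-U_{\ep_*(t)}-(M-M_c)G_t\big\|_1+\ep_*(t)^4\big\|u(t)-U_{\ep_*(t)}\big\|_\infty\longrightarrow0 .
\]
In particular,
\[
\lim_{t\to\infty}\frac{(\log t)^2}{t^2}\|u(t)\|_\infty=384\,d_1d_2\Big(\frac{24}{\nu J}\Big)^2 .
\]
\end{enumerate}
\end{thm}

For $M<M_c$, case (B) is excluded by \cite[Theorem~1.2]{HL}, applied at a positive time. So (D) holds, which confirms the boundedness conjecture of \cite{HL} in the class $\X$. Radial symmetry and the positivity of $\lm_1,\lm_2$ are used throughout, and we do not describe the singularity in case (B).

\medskip\noindent\textbf{Strategy of the proof of Theorem~\ref{thm;class}.}
We first show that a global solution dissipates at most $C\log t$ of its Lyapunov functional up to time $t$. This step adapts to $\R^4$ the logarithmic energy--dissipation estimate of Mao--Liu--Li \cite{MLL26}, which builds on Mizoguchi--Winkler \cite{MW}. Since diffusion in $\R^4$ is transient, the mass then splits into a Gaussian and an atom at the origin, and the atom weighs $0$ or $M_c$.

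The main work concerns the second case. Let $\ell$ be the size of the aggregate and $M_c+\mu$ its mass. To leading order we obtain, for some $k_1>0$,
\begin{equation}\label{reduced}
k_1\frac{d}{dt}\ell^2\approx8\Big(\nu M_c\,\ell^2\log\frac1\ell-\mu\Big),\qquad \frac{d\mu}{dt}\approx-\frac{12M_c}{J}\,\ell^4 .
\end{equation}
The first equation has an unstable equilibrium, created by degradation, and the solution has to follow it. The second one describes the leakage of mass through the tail of the bubble. As the aggregate loses its excess mass, its equilibrium size decreases, and this gives $\ell\sim\ep_*$.

To justify \eqref{reduced} for arbitrary data we use the identity \eqref{keyid} below. It turns the local Pohozaev identity into a second order equation with a maximum principle, and yields a quantitative radial counterpart of Lin's classification \cite{Li} for the fourth order Liouville equation. A localized Lyapunov functional (compare \cite{Ho}) then forces the dissipation to decay. Finally, the delay of the two signals is shown to contribute a total time derivative, up to a small error.

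\medskip\noindent\textbf{Existence of the three behaviors.}

\begin{thm}\label{thm;exist}
For every $M>M_c$, each of {\rm(B)}, {\rm(D)} and {\rm(G)} occurs for some smooth data in $\X$ with $\|u_0\|_1=M$.
\end{thm}

Thus infinite-time blow-up occurs in $\X$ at mass $M$ if and only if $M>M_c$, in contrast with \eqref{KS} for $\tau=\lm=0$.

\medskip\noindent\textbf{Strategy of the proof of Theorem~\ref{thm;exist}.}
Case (B) follows from the energy estimate, as in \cite{MLL26}, and widely spread data give (D). For (G), we start from a bubble with a small excess mass and vary its size. Large bubbles leave the equilibrium of \eqref{reduced} on one side and small ones on the other. A connectedness argument provides a size for which neither happens.

\section{Preliminary estimates}

Integrals with no specified domain are over $\R^4$. Shifting time, we assume that the data belong to $W^{k,1}(\R^4)$ for all $k$. Set
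\[
A_i:=-d_i\Delta+\lm_i,\qquad A:=A_1A_2,\qquad z:=v-K*u,\qquad \tilde z:=w-A_2^{-1}u .
\]
We call the data \emph{well prepared} if $z=\tilde z=0$ initially. Unless a fixed global solution is being considered, the constants $c,C>0$ and those implicit in $\ls$, $\asymp$, $O(\cdot)$ depend only on $d_i,\lm_i,M$ and an upper bound for
\begin{equation}\label{size}
\|z(0)\|_{W^{8,1}}+\|\tilde z(0)\|_{W^{8,1}}+\sup_x\frac{r^4u_0}{1+r}.
\end{equation}
We write $L:=\Delta+\N v\cdot\N$, so that $\frac d{dt}\int u\vp=\int uL\vp$.

In terms of the Bessel function $K_0$,
\[
V(r)=8\int_0^1K_0\big(r\sqrt{\theta\lm_1/d_1+(1-\theta)\lm_2/d_2}\,\big)\,d\theta.
\]
Hence $V$ and its derivatives decay exponentially, and $V=-8\log r+\gamma+V_1$, where
\begin{equation}\label{V1}
\begin{gathered}
rV_1'=2\nu r^2\log\tfrac1r+O(r^2),\qquad r^{-2}|V_1|+|\Delta V_1|\ls\log\tfrac4r\qquad(r\le2),\\
r|\N V_1|+r|\N^3V_1|\ls1\qquad(r>0).
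\end{gathered}
\end{equation}
The mean of $\log|x-x'|$ over the sphere $|x'|=\rho$ is
\begin{equation}\label{mean}
\log\max\{r,\rho\}+\frac{\min\{r,\rho\}^2}{4\max\{r,\rho\}^2}.
\end{equation}
For radial $\vp$, the divergence theorem gives $|\N\vp|\ls r^{1-4/p}\|\Delta\vp\|_p$. Taking $p=2,4,8$,
\begin{equation}\label{rad}
r|\N\vp|\ls\|\Delta\vp\|_2,\qquad|\N\vp|\ls\|\vp\|_{H^3},\qquad|\N\vp|\ls r^{1/2}\|\vp\|_{H^4}.
\end{equation}

\subsection{Bounds on the signals}

\begin{lem}\label{lem;point}
On $[0,T)\times\R^4$,
\[
v\ls\frac{\log(e+1/r)}{(1+r)^3},\qquad|\N^jv|\ls\frac1{r^j(1+r)^{3-j}}\quad(j=1,2),\qquad u\ls\frac{1+r}{r^4}.
\]
The bounds on $v$ also hold for $K*\vp$ if $\vp$ is radial and $\|\vp\|_1\ls1$.
\end{lem}

\begin{pr}{Lemma~\ref{lem;point}}
Let $\Gamma(\tau)$ be the kernel of $\int_0^\tau e^{-\tau'A_1}e^{-(\tau-\tau')A_2}d\tau'$. Then $K=\int_0^\infty\Gamma\,d\tau$ and $|\N^j\Gamma(\tau)|\ls\tau^{1-j/2}e^{-c\tau}G_{C\tau}$. With $u(t):=u_0$ for $t<0$,
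\begin{equation}\label{duh}
v(t)=\int_0^\infty\Gamma(\tau)*u(t-\tau)\,d\tau+e^{-tA_1}z(0)+\Gamma(t)*\tilde z(0).
\end{equation}
The last two terms are radial and $O(e^{-ct})$ in $W^{8,1}$. So they and their first two derivatives are $O(e^{-ct}(1+r)^{-3})$. Averaging the heat kernel over a sphere gives, for radial $\vp$,
\begin{equation}\label{heat}
|G_\tau*\vp|\ls\|\vp\|_1\,\tau^{-1/2}(r+\sqrt\tau)^{-3}.
\end{equation}
The bounds on $v$ and $K*\vp$ follow by integration in $\tau$.

Let $\rho=\min\{r,1\}/2$. On $B_\rho(x)$ the drift is $O(1/\rho)$, and $\int_{B_\rho(x)}u\ls\rho^3/r^3$ by symmetry. The local maximum estimate \cite[Chapter~III]{LSU} gives $u(t,x)\ls\rho^{-1}r^{-3}+\sup_{B_\rho(x)}u_0$.
\end{pr}

Fix a smooth radial $\chi$ supported in $B_1$, with $0\le\chi\le1$, $\chi=1$ on $B_{1/2}$ and $\chi\ge1/2$ on $B_{3/4}$. Put $\om:=\chi^2$, $f:=\om u$, $h:=ue^{-v}$, and
\begin{gather*}
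\mu:=\int f-M_c,\qquad I:=\int fr^2,\qquad S:=\int_{r>1/2}\frac u{r^2},\qquad Q:=\int_{r>1/2}\Big(\frac u{r^5}+u^2\Big),\\
D:=\int u|\N\log h|^2,\qquad D_\om:=\int f|\N\log h|^2,\\
\Lambda^2:=\|z\|_{H^3}^2+\|\tilde z\|_{H^1}^2,\qquad\eta^2:=D_\om+Q+\Lambda^2 .
\end{gather*}
Lemma~\ref{lem;point}, the nonnegativity of $v$ and Hardy's inequality for $\sqrt h$ give
\begin{equation}\label{QS}
Q\ls\int_{r>1/2}ur^{-3}\ls S\ls\min\{1,D\}.
\end{equation}
From $\pt_tu=\N\cdot(u\N\log h)$ we obtain, for Lipschitz $\vp$,
\begin{equation}\label{speed}
\Big|\frac d{dt}\int f\vp\Big|\ls\eta\Big(\int f|\N\vp|^2+Q\sup_{B_1}\vp^2\Big)^{1/2},\qquad|\mu'|=\Big|\int uL\om\Big|\ls Q .
\end{equation}
The next lemma controls the delay of the signals. A related estimate is used in \cite{MLL26}.

\begin{lem}\label{lem;z}
For a large constant $C_0$, the function $\Theta:=\|z\|_{H^2}^2+C_0\|\tilde z\|_2^2$ satisfies
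\[
\Theta'+c\Lambda^2\le C(D_\om+Q),\qquad\|\pt_tv\|_2^2\ls\Theta\ls\Lambda^2 .
\]
\end{lem}

\begin{pr}{Lemma~\ref{lem;z}}
For radial $\vp\in H^3$,
\[
\int\vp\,\pt_tu=-\int f\N\log h\cdot\N\vp+\int u\big[\N\cdot((1-\om)\N\vp)+(1-\om)\N v\cdot\N\vp\big].
\]
By \eqref{rad}, $\|\pt_tu\|_{H^{-3}}^2\ls D_\om+Q$. Now
\[
\pt_t\tilde z+A_2\tilde z=-A_2^{-1}\pt_tu,\qquad\pt_tz+A_1z=\tilde z-A^{-1}\pt_tu .
\]
We add $C_0$ times the $L^2$ energy estimate for $\tilde z$ to the $H^2$ energy estimate for $z$. The last assertion follows from $\pt_tv=\tilde z-A_1z$.
\end{pr}

\subsection{Pohozaev and virial identities}
At a fixed time we use the variable $s=\log r\in\R$, and primes on the following functions denote $d/ds$:
\begin{gather*}
N(s):=\frac1{M_c}\int_{B_r}f,\qquad n:=N'=\frac{2\pi^2r^4f}{M_c},\\
a(s):=\int_{-\infty}^se^{-2(s-\tau)}n(\tau)\,d\tau,\qquad b(s):=\int_s^\infty e^{-2(\tau-s)}n(\tau)\,d\tau .
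\end{gather*}
By \eqref{mean},
\begin{equation}\label{g}
g(s):=\frac{r\pt_r(\log|\cdot|*f)}{M_c}=N-\frac a2+\frac b2=\frac1{M_c}\int f(x')\Big[1-\Pi\Big(\frac{|x'|}r\Big)\Big]dx',
\end{equation}
where $\Pi(\theta)=\theta^2/2$ for $\theta\le1$ and $\Pi(\theta)=1-1/(2\theta^2)$ for $\theta\ge1$. Note that $0\le\Pi\le\min\{1,\theta^2/2\}$ and $0\le\Pi'\le\min\{1,\theta\}$. Since $a'=n-2a$ and $b'=2b-n$,
\begin{equation}\label{grel}
g'=a+b\ge0,\qquad N=g-\frac{g''}4,\qquad n=g'-\frac{g'''}4,\qquad4ab=g'^2-\frac{g''^2}4 .
\end{equation}
When $f$ is replaced by $U_\ep$, one finds $g=r^2/(\ep^2+r^2)$.

The drift decomposes as
\begin{equation}\label{drift}
r\pt_rv=-8g+M_c^{-1}r\pt_r(V_1*f)+r\pt_rK*(u-f)+r\pt_rz .
\end{equation}
By \eqref{V1} and \eqref{mean}, $|\Delta V_1*f|\ls\log(e/r)$ on $B_1$. Together with \eqref{rad}, this gives
\begin{equation}\label{drift2}
\begin{gathered}
|\N V_1*f|\ls r\log(e/r)\ \text{ on }B_1,\\
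|\N K*(u-f)|\ls\sqrt Q,\qquad|\N z|\ls\min\{\Lambda,\sqrt\Theta/r\}\ \text{ on }\R^4 .
\end{gathered}
\end{equation}

\begin{lem}\label{lem;poh}
The function $\er:=n-4N(1-N)+4ab$ satisfies
\begin{equation}\label{poh}
|\er(s)|\ls\eta\min\{r,1\}+\min\{r,\ I\log(e+1/I)\},\qquad s\in\R .
\end{equation}
Moreover,
\begin{equation}\label{vir}
\frac{dI}{dt}=\Big(1+\frac\mu{M_c}\Big)\Big(4\nu\int fr^2\log\frac1r-8\mu\Big)+2\int fx\cdot\N z+O(I+Q).
\end{equation}
\end{lem}

\begin{pr}{Lemma~\ref{lem;poh}}
Multiply $\N f-f\N v=f\N\log h+u\N\om$ by $x$ and integrate over $B_r$. We have $\int_{B_r}x\cdot\N f=M_c(n-4N)$. Since $(ab)'=n(b-a)$, we also have $8\int_{B_r}fg=4M_c(N^2+ab)$. Hence
\[
M_c\er=\int_{B_r}x\cdot(f\N\log h+u\N\om)+\int_{B_r}f\,(x\cdot\N v+8g).
\]
Now \eqref{poh} follows from \eqref{drift}, \eqref{drift2} and $\int fr^2\log(e/r)\ls I\log(e+1/I)$. The last bound is obtained by splitting the integral at $r=\sqrt I$.

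Next, $I'=8\int f+2\int fx\cdot\N v+O(Q)$, and $K*(u-f)$ contributes $O(\sqrt{IQ})$. With $\rho=|x-x'|$, symmetrization and \eqref{V1} give
\[
2\int fx\cdot\N K*f=\frac1{M_c}\iint f(x)f(x')\Big(-8+2\nu\rho^2\log\frac1\rho\Big)+O(I).
\]
Up to $O(|x|^2+|x'|^2)$, the function $\rho^2\log(1/\rho)$ equals
\[
|x|^2\log\frac1{|x|}+|x'|^2\log\frac1{|x'|}-2x\cdot x'\log\frac1{|x|+|x'|}.
\]
The last term integrates to zero, and \eqref{vir} follows.
\end{pr}

\subsection{A lower bound on the Lyapunov functional}
The Lyapunov functional of \eqref{FS} is
\[
\F:=\int u\log u-\int uv+\frac12\langle Av,v\rangle+\frac12\|\pt_tv\|_2^2,
\]
and $\F'=-D-\langle(A_1+A_2)\pt_tv,\pt_tv\rangle\le-D$, see \cite{FS17} and \cite[Section~3.1]{HL}. We also need the localized functionals
\[
E:=\F-\int(1-\om)u\log u-\int f,\qquad\Hc(f):=\int f\log f+\frac4{M_c}\iint f(x)f(x')\log|x-x'| .
\]
Write $v=K*u+z$ and note that $\int(u-f)K*(u+f)\ls Q$. With $M_f:=M_c+\mu$, we find
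\begin{equation}\label{EH}
E=\Hc(f)-M_f-\frac{\gamma M_f^2}{2M_c}+\frac12\langle Az,z\rangle+\frac12\|\pt_tv\|_2^2+O\big(Q+I\log(e+1/I)\big).
\end{equation}
By \eqref{mean}, the interaction term in $\Hc(f)$ equals $M_c\int(8snN+ng')\,ds$. An integration by parts then gives
\begin{equation}\label{Hs}
\Hc(f)=M_c\int_{-\infty}^0\big[n\log n+4N(1-N)+ng'\big]ds+M_f\log\frac{M_c}{2\pi^2}.
\end{equation}

\begin{prop}\label{prop;F}
If $0\le t_1<T-1$, then
\[
-\F(t_1)\le C\log\Upsilon,\qquad\Upsilon:=2+t_1+\|r^2u_0\|_1+\F(0)_+ .
\]
In particular, a global solution satisfies $\int_0^t(D+\eta^2)\,d\tau=O(\log t)$ as $t\to\infty$.
\end{prop}

\begin{pr}{Proposition~\ref{prop;F}}
As in \cite{MLL26}, we use $n\log n\ge n\log q-q$ with $q=N|1-N|$, and $\int n\log q\,ds=\int\log(N|1-N|)\,dN\ge-C$. Since $4N(N-1)\le\er$, we obtain from \eqref{Hs} and \eqref{poh}
\[
-\Hc(f)\le C+5M_c\int_{-\infty}^0N(N-1)_+ds\le C+C\log(1+\eta).
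\]
Let $X:=-\F$, which is nondecreasing, and let $t\le t_1+1$. Lemma~\ref{lem;z} and \eqref{QS} give
\begin{equation}\label{diss}
\int_0^t(D+\eta^2)\ls1+\F(0)+X(t)\ls\Upsilon+X(t)_+ .
\end{equation}
The moment $M_2:=\int ur^2$ satisfies $(\sqrt{M_2})'\le\sqrt D$, so $M_2\ls\Upsilon(\Upsilon+X_+)$. Comparison with the Gaussian $G_{1+M_2}$ yields $\int u(\log u)_-\ls\log(2+M_2)$. By \eqref{EH},
\[
X\le C\log\Upsilon+C\log(1+X_+)+C\log(1+\eta).
\]
Suppose that $X(t_1)\ge C_1\log\Upsilon$ with $C_1$ large. Then $\eta^2\ge e^{cX}$ on $[t_1,t_1+1]$, with $c$ independent of $C_1$. By \eqref{diss}, $Z(t):=\int_{t_1}^te^{cX}\le C(\Upsilon+X(t))$. For $t\ge t_1+1/2$ we have $Z\ge\Upsilon^{cC_1}/2\ge2C\Upsilon$, and so $Z'\ge e^{cZ/(2C)}$. For large $C_1$, this makes $Z$ infinite before $t_1+1$, a contradiction. The last assertion follows from \eqref{diss}.
\end{pr}

\section{Dispersion and concentration of global solutions}

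This section is devoted to the following alternative.

\begin{prop}\label{prop;alt}
Let $T=\infty$. There is $m_\infty\in\{0,M_c\}$, with $m_\infty<M$, such that, as $t\to\infty$,
\begin{equation}\label{split}
\int_{B_\rho}u(t)\to m_\infty\quad\text{for all }\rho>0,\qquad\|(1-\om)u(t)-(M-m_\infty)G_t\|_1\to0 .
\end{equation}
If $m_\infty=0$, then {\rm(D)} holds.
\end{prop}

The outer part $\bar u:=(1-\om)u$ solves
\begin{equation}\label{outer}
\pt_t\bar u-\Delta\bar u=f_0+\N\cdot f_1,\qquad f_0:=-uL\om,\quad f_1:=2u\N\om-\bar u\N v .
\end{equation}
Here $|f_0|+|f_1|\ls ur^{-3}\mathbf 1_{\{r>1/2\}}$, and $f_0$ is supported in $B_1$.

\begin{lem}\label{lem;trans}
For $\rho>0$ and $0\le t\le t'<T$,
\[
\int_0^T\!\!\int_{r>\rho}ur^{-3}\le C(\rho),\qquad\int_t^{t'}Q\ls|\mu(t)|+|\mu(t')|+S(t)+S(t').
\]
\end{lem}

\begin{pr}{Lemma~\ref{lem;trans}}
By Lemma~\ref{lem;point}, $|\N v|\le\beta(r):=Cr^{-1}(1+r)^{-2}$. For $j\in\{3,5\}$, let $q\ge0$ vanish for $r\le\rho$ and solve $\pt_rq+(3/r-\beta)q=r^{-j}$ for $r>\rho$. At infinity, $q=O(r^{-2})$ if $j=3$ and $q=O(r^{-3})$ if $j=5$. Thus $\zeta(r):=\int_r^\infty q$ is bounded, and
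\begin{equation}\label{zeta}
L\zeta\le-r^{-j}\mathbf 1_{\{r>\rho\}}.
\end{equation}
The choice $j=3$ gives the first bound. For $j=5$ and $\rho=1/2$, we have $\int u\zeta=\zeta(0)(M_c+\mu)+O(S)$. This gives the second bound with $Q_0:=\int_{r>1/2}ur^{-5}$ in place of $Q$.

Finally, $\bar W:=(-\Delta)^{-1}\bar u$ satisfies $0\le\bar W\le\bar W(0)\ls S$ and $|\N\bar W|\ls r^{-3}$. Testing \eqref{outer} with $\bar W$ yields
\[
\frac12\frac d{dt}\int\bar u\bar W+\|\bar u\|_2^2\le CQ_0 .
\]
Since $Q\ls Q_0+\|\bar u\|_2^2$, the lemma follows.
\end{pr}

\begin{pr}{Proposition~\ref{prop;alt}}
Let $\vp\in C_c^\infty$ be constant near the origin. By Lemma~\ref{lem;trans}, $\frac d{dt}\int u\vp$ is integrable in time, and so is $\int u\vp$ if $\vp(0)=0$. This proves the first limit in \eqref{split} for some $m_\infty\ge0$, and hence $I\to0$. For $\zeta$ as in \eqref{zeta}, $m_\infty\zeta(0)\le\int u(1)\zeta<M\zeta(0)$. Thus $m_\infty<M$.

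By Proposition~\ref{prop;F}, $\eta\to0$ along a sequence of times tending to infinity. Since $\er(0)=4N(0)(N(0)-1)$, the bound \eqref{poh} gives $m_\infty\in\{0,M_c\}$.

The function $\|f_0\|_1+\|f_1\|_1$ is bounded and integrable in time. Duhamel's formula for \eqref{outer} therefore gives
\[
\lim_{t'\to\infty}\ \sup_{t>t'}\|\bar u(t)-e^{(t-t')\Delta}\bar u(t')\|_1=0 .
\]
The second limit in \eqref{split} follows from the $L^1$ asymptotics of the heat equation.

Let $m_\infty=0$. In \eqref{duh}, split $u$ at a radius $R>1$. By Lemma~\ref{lem;point} and \eqref{heat},
\[
G_\tau*(u\mathbf 1_{\{r>R\}})\ls\min\{R^{-3},\tau^{-1/2}r^{-3}\}\le R^{-2}\tau^{-1/6}r^{-1}.
\]
Hence $r|\N v(t)|\ls\sup_{t'\ge t/2}\int_{B_R}u(t')+R^{-2}+e^{-ct}$, and so $r|\N v|\le1/2$ for large $t$. Hardy's inequality $\|u/r\|_2\le\|\N u\|_2$ shows that
\begin{equation}\label{L2}
\|r\N v\|_\infty\le\frac12\quad\Longrightarrow\quad\frac d{dt}\|u\|_2^2\le-\|\N u\|_2^2 .
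\end{equation}
Nash's inequality gives $\|u\|_2=O(1/t)$, and then $\|\N v\|_\infty=O(1/t)$ by \eqref{duh}. The functions $(\tau,x)\mapsto t^2u(t\tau,\sqrt t\,x)$, $1/2\le\tau\le1$, thus solve equations with uniformly bounded drifts. At $\tau=1$ they are uniformly bounded and uniformly H\"older continuous \cite[Chapter~III]{LSU}. By \eqref{split} they converge to $MG_1$ in $L^1$, hence in every $L^p$.
\end{pr}

\section{Convergence to the bubble}

We fix $\sigma:=10^{-3}$.

\begin{def*}[trapped solution]
A solution is trapped on $[t_0,t_1]$ if
\begin{equation}\label{trap}
I(t)+|\mu(t)|+\Theta(t)+\int_t^{t_1}\eta^2\le t^{-1+\sigma}\qquad\text{for all }t\in[t_0,t_1].
\end{equation}
The case of the interval $[t_0,\infty)$, with $t_1=\infty$, is included.
\end{def*}

\begin{prop}\label{prop;trap}
A global solution with $m_\infty=M_c$ is trapped on $[t_0,\infty)$ for some $t_0$.
\end{prop}

\subsection{Quantitative rigidity}
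The number $E_*:=\Hc(U_\ep)-M_c-\gamma M_c/2$ does not depend on $\ep$.

\begin{lem}\label{lem;rigid}
Let $0<\kappa<1/2$. There is $\delta_0>0$ such that, at any time with $|\mu|+I+\eta\le\delta_0$, one can find $\ep>0$ satisfying
\[
\ep^2\ls I\ls|\mu|+\eta^2,\qquad\big\|\sqrt f-\sqrt{U_\ep}\big\|_2+|\mu|+|E-E_*|\ls\eta^{1-\kappa}.
\]
The constants depend also on $\kappa$.
\end{lem}

\begin{pr}{Lemma~\ref{lem;rigid}}
Put $\beta:=\kappa/4$ and $\delta:=(\eta+I\log(1/I))^{1-\beta}$. By \eqref{poh}, $|\er|\ls\delta e^{\beta s}$ on $\R$.

\smallskip\noindent\textbf{Step 1: a maximum principle.}
Inserting \eqref{grel} in the definition of $\er$ gives
\[
g'''-4(1-2g)g''-4g'-4g'^2+16g(1-g)=-4\er .
\]
Let $k:=g'-2g(1-g)$. Then $k'=g''-2(1-2g)g'$ and $k''=g'''-2(1-2g)g''+4g'^2$, so the previous equation is exactly
\begin{equation}\label{keyid}
k''-2(1-2g)k'-8(1+g')k=-4\er .
\end{equation}
We have $0\le g\le2$ and $0\le g'\le2$. So the operator on the left maps $e^{\beta s}$ to a function below $-4e^{\beta s}$. Also, $k$ is bounded and vanishes at $-\infty$. The maximum principle gives $|k|\ls\delta e^{\beta s}$. Using \eqref{keyid} on unit intervals, we get $|k'|\ls\delta e^{\beta s}$ as well.

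\smallskip\noindent\textbf{Step 2: the Riccati equation.}
Since $g(-\infty)=0$ and $g(0)=1+(\mu-I/2)/M_c$, there is $s_0=\log\ep<0$ with $g(s_0)=1/2$. Let $g_*,N_*,n_*$ be the functions associated with $U_\ep$. For them, $k=\er=0$. The difference $\vp:=g-g_*$ solves $\vp'=2(1-2g_*)\vp-2\vp^2+k$ with $\vp(s_0)=0$, that is,
\[
\vp(s)=\int_{s_0}^s\frac{\cosh^2(\tau-s_0)}{\cosh^2(s-s_0)}\,(k-2\vp^2)(\tau)\,d\tau .
\]
The kernel is at most $4e^{-2|s-\tau|}$. A continuity argument gives $|\vp|\ls\delta e^{\beta s}$ for $s\le0$. By Step~1, the same bound holds for $\vp'$ and $\vp''$. Now \eqref{grel} and $n=4N(1-N)-4ab+\er$ yield
\begin{equation}\label{close}
|g-g_*|+|g'-g_*'|+|N-N_*|+|n-n_*|\ls\delta e^{\beta s},\qquad s\le0 .
\end{equation}
At $s=0$ this gives $|\mu|\ls\delta+\ep^4$. At $s=s_0$, where $N_*=1/2$, it gives $\ep^2\ls I$.

\smallskip\noindent\textbf{Step 3: the density.}
By \eqref{drift}, \eqref{drift2} and \eqref{close},
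\[
v=\bar v-4\log(\ep^2+r^2)+O\big(\delta+r^2\log(e/r)\big)\qquad\text{on }B_1,
\]
where the constant $\bar v$ is $O(1)$ by Lemma~\ref{lem;point}. Since $D_\om=4\int\om e^v|\N\sqrt h|^2$, the Cauchy--Schwarz inequality gives, for $r\le3/4$,
\[
\big|\sqrt{h(r)}-\sqrt{h(\ep)}\big|^2\ls\eta^2\Big|\int_\ep^r\frac{(\ep+\rho)^8}{\rho^3}d\rho\Big|\ls\eta^2\frac{(\ep+r)^8}{r^2}.
\]
We multiply by $e^v$ and find $\alpha>0$ such that
\begin{equation}\label{sqrt}
\sqrt u=\alpha\sqrt{U_\ep}\,\exp\big[O(\delta+r^2\log(e/r))\big]+O(\eta/r)\qquad\text{on }B_{3/4}.
\end{equation}
Taking $L^2$ norms on $B_{1/2}$ shows that $\alpha\asymp1$. Taking them on $B_{3/4}\setminus B_{1/2}$, where the mass is $O(Q)$, shows that $\ep^2\ls\eta$. It also follows from \eqref{sqrt} that $I\ls\ep^2+\eta^2\ls\eta$. Hence $\delta+|\mu|\ls\eta^{1-2\beta}$, and \eqref{sqrt} gives
\[
\big\|\sqrt f-\alpha\sqrt{U_\ep}\big\|_2\ls\delta+\ep^2|\log\ep|^{3/2}+\eta\ls\eta^{1-2\beta}.
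\]
Comparing masses, we obtain $|\alpha-1|\ls\eta^{1-2\beta}$.

\smallskip\noindent\textbf{Step 4: the energy and the second moment.}
Formula \eqref{Hs} holds for $U_\ep$ with the integral taken over $\R$, and the part $s>0$ is $O(\ep^4|\log\ep|)$. The function $n\mapsto n\log n$ is H\"older continuous of order $1-\beta$ on bounded sets. So \eqref{close} gives $|\Hc(f)-\Hc(U_\ep)|\ls\eta^{1-3\beta}$, and \eqref{EH} gives the bound on $E-E_*$.

Finally, $\int fr^2\log(1/r)\ls|\mu|+I+\eta^2$ by \eqref{vir} and \eqref{speed}. The annulus $\ep<r<2\ep$ carries a mass bounded from below. Hence $\ep^2|\log\ep|\ls|\mu|+\ep^2+\eta^2$. As $\ep$ is small, $I\ls\ep^2+\eta^2\ls|\mu|+\eta^2$.
\end{pr}

\subsection{Decay of the localized dissipation}

\begin{lem}\label{lem;E}
For a small constant $c_0>0$, the function $\E:=E+c_0\Theta$ satisfies
\[
\E'+c\eta^2\le C\big(Q\log t+t^{-2}\big),\qquad t\ge2 .
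\]
\end{lem}

\begin{pr}{Lemma~\ref{lem;E}}
The computation of $\F'$ also gives
\[
E'\le\int(\om\log u-v)\pt_tu=-D_\om+\int(h\log h-h)\,\N\cdot(e^v\N\om)-\int uL\big((1-\om)v\big).
\]
On the support of $\N\om$ we have $h\asymp u\ls1$, so $|h\log h|\ls u\log t+t^{-2}$. In the last integral, the region $r\le2$ contributes $O(Q)$. For $r>2$, the function $K*f$ and its derivatives decay exponentially, while $\|K*(u-f)+z\|_{H^2}\ls\sqrt Q+\Lambda$. Thus
\[
E'+D_\om\le C\big(Q\log t+t^{-2}+\sqrt Q\,\Lambda\big).
\]
We conclude by Lemma~\ref{lem;z} and Young's inequality.
\end{pr}

\begin{pr}{Proposition~\ref{prop;trap}}
We know that $|\mu|+I\to0$. Suppose that, for some $\theta\in(-1,1)$,
\begin{equation}\label{loop}
\int_t^{2t}\eta^2=O(t^{-\theta})\qquad\text{as }t\to\infty .
\end{equation}
By Proposition~\ref{prop;F}, this is true for $\theta<0$. We can choose $\tau_j\in[2^j,2^{j+1}]$ with $\eta(\tau_j)^2\ls2^{-(1+\theta)j}$ and $D(\tau_j)\ls j2^{-j}$. Let $\theta':=(1-\kappa)(1+\theta)/2$. Lemma~\ref{lem;rigid} and \eqref{QS} give
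\[
|\mu|+S+|\E-E_*|\ls2^{-\theta'j}\qquad\text{at }t=\tau_j .
\]
By Lemmas~\ref{lem;trans} and~\ref{lem;E}, $\int_{\tau_j}^{\tau_{j+1}}\eta^2\ls j2^{-\theta'j}$. Since $\kappa$ is arbitrary, \eqref{loop} holds with every exponent below $(1+\theta)/2$. By iteration, $\int_t^\infty\eta^2=O(t^{-\theta})$ for every $\theta<1$.

By \eqref{speed}, $|\mu(t)|\ls\int_t^\infty Q=O(t^{-\theta})$. Choose $t'\in[t-1,t]$ with $\eta(t')^2=O(t^{-\theta})$. Lemma~\ref{lem;rigid} gives $(I+\Theta)(t')=O(t^{-\theta})$. Since $(I+\Theta)'\le C(I+\eta^2)$, the same bound holds at time $t$. Any $\theta>1-\sigma$ now gives \eqref{trap}.
\end{pr}

\section{Infinite-time blow-up}

Put
\[
c_1:=\frac{\nu M_c}2,\qquad c_2:=\frac{12M_c}J,\qquad\mu_*(y):=c_1y\log\frac1y,
\]
so that $\ep_*(t)^2=c_1\log t/(c_2t)$. We treat two situations at once.
\begin{enumerate}
\item[(a)] The solution is global with $m_\infty=M_c$. It is then trapped with $t_1=\infty$, and the statements below are meant for large $t$.
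\item[(b)] $M>M_c$, and the solution starts at a large time $t_0$ from the well prepared data with
\begin{equation}\label{data}
\begin{gathered}
u(t_0)=\Big(1+\frac{\mu_0}{M_c}\Big)\om U_{\ep_0}+M_0G_{t_0},\\
\mu_0:=c_1\ep_*(t_0)^2\log t_0,\qquad\ep_0^2:=\vartheta\,\ep_*(t_0)^2 .
\end{gathered}
\end{equation}
Here $\vartheta\in[1/4,4]$, and $M_0>0$ is such that the mass is $M$. The solution is assumed to be trapped on $[t_0,t_1]$, and the statements below are meant for $t\in[t_0,t_1]$.
\end{enumerate}
In (b), the quantity \eqref{size}, taken at time $t_0$, is uniformly bounded. All constants and all $o(\cdot)$ terms, which refer to $t\to\infty$, are then uniform in $\vartheta,t_0,t_1$. We use Lemma~\ref{lem;rigid} with $\kappa=\sigma/4$, and write $t^{\theta+}$ for $t^{\theta+j\sigma}$ with some $j\in[0,5]$.

\subsection{Estimates for trapped solutions}

\begin{lem}\label{lem;tail}
There holds
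\[
Q+\int u\min\{r^5,r^{-3}\}\ls t^{-3/2+},\qquad S\ls t^{-1}.
\]
By interpolation with $I$, it follows that $\int fr^3\ls t^{-7/6+}$ and $\int fr^4\ls t^{-4/3+}$.
\end{lem}

\begin{pr}{Lemma~\ref{lem;tail}}
By \eqref{g}, $g\ge1-(|\mu|+I/r^2)/M_c$. By \eqref{drift} and \eqref{drift2}, there is a fixed $r_0\in(0,1/2)$ such that $r\pt_rv\le-15/2+CI/r^2$ for $r\le r_0$. Define $\zeta$ by $\zeta(0)=0$ and
\[
\pt_r\zeta=r^4\quad(r\le r_0),\qquad\pt_r\zeta=r_0^7r^{-3}e^{C_1(1/r-1/r_0)}\quad(r>r_0),
\]
where $C_1\ge1+\sup r^2|\N v|$. Then $\zeta\asymp\min\{r^5,1\}$. We have $L\zeta=r^3(7+r\pt_rv)$ for $r<r_0$ and $L\zeta=(\pt_rv-C_1r^{-2})\pt_r\zeta$ for $r>r_0$. Hence
\[
L\zeta\le-c(1+r)^{-5}\zeta+CI^{3/2}.
\]
For $j=2,3$, let $\Psi_j(\tau):=e^{\tau\Delta}r^{-j}\asymp(\tau+r^2)^{-j/2}$. This function is radially decreasing, and $|\N\Psi_j|\ls r\Psi_j/\tau$.

Fix $t$, and let $\tau=1+t-t'$ for $\max\{t_0,t/2\}\le t'\le t$. Since $\N\zeta\cdot\N\Psi_3\le0$, the function $\vp:=\zeta\Psi_3(\tau)$ satisfies
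\[
(\pt_{t'}+L)\vp\le\Big(\frac C{\tau(1+r)^2}-\frac c{(1+r)^5}\Big)\vp+\frac{CI^{3/2}}{\tau^{3/2}}\le\frac{C\vp}{\tau^{5/3}}+\frac{CI^{3/2}}{\tau^{3/2}}.
\]
At the left endpoint, $\int u\vp\ls t^{-3/2}$. This follows from mass conservation if the endpoint is $t/2$, and from \eqref{data} otherwise. Gronwall's lemma and \eqref{QS} give the first estimate.

Likewise, $\int\bar u\Psi_2(\tau)\ls t^{-1}$ at the left endpoint. By \eqref{outer} and the first estimate, its derivative in $t'$ is $O(\tau^{-1}t^{-3/2+})$. This gives the bound on $S$.
\end{pr}

We define the size of the aggregate by
\[
\ell(t):=\int fr\Big/\int U_1r,\qquad y:=\ell^2 .
\]
Then $y\ls I$, and $|\ell'|\ls\eta$ by \eqref{speed}.

\begin{lem}\label{lem;prof}
There holds $\int|f-U_\ell|\,r\ls\sqrt I\,\eta^{1-\kappa}$. Moreover, if $j\in\{1,2\}$ and $\vp$ is radial with $\vp(0)=0$ and $|\N\vp|\le r^{j-1}$, then
\begin{equation}\label{weak}
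\Big|\int(f-U_\ell)\vp\Big|\ls t^{-j/2-1/12+}.
\end{equation}
\end{lem}

\begin{pr}{Lemma~\ref{lem;prof}}
By scaling,
\begin{equation}\label{UU}
\int|U_\ep-U_\ell|\,r^j\ls|\ep-\ell|(\ep+\ell)^{j-1}.
\end{equation}
The first assertion is trivial if $\eta\ge\delta_0/2$. Otherwise, Lemma~\ref{lem;rigid}, the Cauchy--Schwarz inequality and Lemma~\ref{lem;tail} give
\begin{equation}\label{strong}
\int|f-U_\ep|\,r\ls\sqrt I\,\eta^{1-\kappa},\qquad\int|f-U_\ep|\,r^2\ls t^{-2/3+}\eta^{1-\kappa}+\ep^4 .
\end{equation}
Since $|\ell-\ep|\ls\int|f-U_\ep|\,r$, the first assertion follows from \eqref{UU}.

Next, choose $t'\in[t-t^{-1/6},t]$ with $\eta(t')^2\ls t^{-5/6+}$, and let $\ep$ correspond to $t'$. By \eqref{strong}, $\int|f(t')-U_\ep|\,r^j\ls t^{-j/2-1/12+}$. In (b) with $t-t^{-1/6}<t_0$, this bound holds with $t'=t_0$ and $\ep=\ep_0$. Since $\int_{t'}^t\eta\ls t^{-7/12+}$, we obtain from \eqref{speed} the estimate \eqref{weak} at time $t$ with $U_\ep$ in place of $U_\ell$. The choice $\vp=r$ gives $|\ell(t)-\ep|\ls t^{-7/12+}$, and \eqref{UU} completes the proof.
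\end{pr}

\subsection{Modulation equations}
The leakage of mass is measured by
\[
p(t):=\int u\psi-M_c,\qquad\psi(r):=\frac1J\int_r^\infty e^{\gamma-V(\rho)}\frac{d\rho}{\rho^3}.
\]
We have $\Delta\psi+\N V\cdot\N\psi=0$ and $\psi(0)=1$. Also, $\pt_r\psi=-J^{-1}r^5(1+O(r))$ on $B_1$, while $\psi\asymp r^{-2}$ and $|\pt_r\psi|\asymp r^{-3}$ for $r\ge1/2$. By Lemma~\ref{lem;tail},
\begin{equation}\label{pmu}
p-\mu=\int\bar u\psi+O(t^{-3/2+})=O(1/t).
\end{equation}

\begin{prop}\label{prop;mod}
There are a constant $k_1>0$ and a function $Y=(k_1+o(1))y+O(t^{-13/12+})$ such that
\begin{align}
Y'&=8(\mu_*(y)-\mu)+O(y)+\er_1,&\int_t^{\min\{t+1,t_1\}}|\er_1|&\ls t^{-13/12+},\label{modY}\\
p'&=-c_2y^2+\er_2,&\int_t^{\min\{2t,t_1\}}|\er_2|&\ls t^{-13/12+}.\label{modp}
\end{align}
\end{prop}

\begin{pr}{Proposition~\ref{prop;mod}}
\textbf{Step 1: the virial identity.}
We have $\int U_\ell r^2=2M_cy$. Apply \eqref{weak} to $r^2$, and to $r^2\log_+(1/\max\{r,1/t\})$, whose gradient is $O(r\log t)$. This gives
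\[
I=2M_cy+O(t^{-13/12+}),\qquad\int fr^2\log\frac1r=M_cy\log\frac1y+O(y+t^{-13/12+}).
\]
Let $W_\ell:=\ell\pt_\ell U_\ell=-\N\cdot(xU_\ell)$. By \eqref{vir}, \eqref{drift2} and Lemma~\ref{lem;prof},
\begin{equation}\label{vir2}
I'=8(\mu_*(y)-\mu)+2\langle W_\ell,z\rangle+O\big(y+t^{-13/12+}+\sqrt I\,\eta^{2-\kappa}\big).
\end{equation}

\smallskip\noindent\textbf{Step 2: the delay of the signals.}
The equations for $v$ and $w$ give $z=-\pt_t(A^{-1}w+A_1^{-1}v)$. With $\Tc:=A^{-1}(A_1^{-1}+A_2^{-1})$, we write
\[
A^{-1}w+A_1^{-1}v=\Tc U_\ell+\varpi,\qquad\varpi:=\Tc(u-U_\ell)+A^{-1}\tilde z+A_1^{-1}z .
\]
Setting $\Phi(\ell):=\int_0^\ell\langle W_\rho,\Tc W_\rho\rangle\,d\rho/\rho$, we obtain
\begin{equation}\label{fric}
\langle W_\ell,z\rangle=-\frac d{dt}\big[\Phi(\ell)+\langle W_\ell,\varpi\rangle\big]+\ell'\langle\pt_\ell W_\ell,\varpi\rangle .
\end{equation}
The symbol of $\Tc$ is positive, bounded by $C|\xi|^{-6}$, and asymptotic to a multiple of $|\xi|^{-6}$. Also, $\widehat W_1(\xi)=O(\min\{|\xi|^2,1\})$. Scaling and dominated convergence give $2\Phi(\ell)=(k_0+o(1))y$ for some $k_0>0$.

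By \eqref{rad} and \eqref{weak}, $\|u-U_\ell\|_{H^{-3}}\ls|\mu|+\sqrt Q+t^{-7/12+}\ls t^{-7/12+}$. Using \eqref{rad} again,
\[
|\N\varpi|\ls t^{-7/12+}+r^{1/2}\sqrt\Theta .
\]
The functions $W_\ell$ and $\ell\pt_\ell W_\ell$ have zero mean and are $O(U_\ell)$. Hence
\[
|\langle W_\ell,\varpi\rangle|\ls t^{-13/12+},\qquad|\ell'\langle\pt_\ell W_\ell,\varpi\rangle|\ls\eta\,t^{-7/12+}.
\]
Now \eqref{modY} follows from \eqref{vir2}, \eqref{fric} and \eqref{trap}, with
\[
Y:=I+2\Phi(\ell)+2\langle W_\ell,\varpi\rangle,\qquad k_1:=2M_c+k_0 .
\]

\smallskip\noindent\textbf{Step 3: the leakage.}
We have $p'=\int u\,\pt_r\psi\,\pt_r(v-V)$. Recall that $|\Delta\N V_1|\ls1/r$ and that $1/r$ is superharmonic. So the mean of $\N V_1$ over a sphere of radius $\rho$ centered at $x$ is $\N V_1(x)+O(\rho^2/r)$. Thus $r|\N V_1*f-M_f\N V_1|\ls I$. By \eqref{g}, \eqref{drift} and \eqref{drift2},
\[
r\pt_r(v-V)=\frac8{M_c}\int f(x')\Pi\Big(\frac{|x'|}r\Big)dx'+O(I+|\mu|+r\eta).
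\]
The integral is at most $I/r^2$. Hence, by Lemma~\ref{lem;tail},
\[
p'=-\frac8{JM_c}\iint f(x)f(x')\,|x|^4\Pi\Big(\frac{|x'|}{|x|}\Big)+O\big(t^{-13/6+}+\eta\,t^{-3/2+}\big).
\]
The kernel vanishes when $x=0$ or $x'=0$. Its gradients in $x$ and $x'$ are $O(|x||x'|^2)$ and $O(|x|^2|x'|)$, respectively. By \eqref{weak}, we may replace each $f$ by $U_\ell$ with an error $O(t^{-25/12+})$. Finally,
\[
\frac1{M_c}\int U_\ell(x')\Pi\Big(\frac{|x'|}r\Big)dx'=\frac y{y+r^2},\qquad\int U_\ell\frac{yr^4}{y+r^2}=M_cy^2\int_0^\infty\frac{6\theta^3d\theta}{(1+\theta)^5}=\frac32M_cy^2 .
\]
This proves \eqref{modp}, since $\int_t^{\min\{2t,t_1\}}\eta\le t^{\sigma/2}$.
\end{pr}

The next lemma expresses the instability of the equilibrium $\mu_*(y)=\mu$.

\begin{lem}\label{lem;exit}
For $\theta\in(0,1)$ there is $T_\theta>0$ such that the following holds for large $t$. If
\[
\pm\big(\mu_*(y(t))-\mu(t)\big)\ge\theta\big(|\mu(t)|+1/t\big),
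\]
then $t_1<t+T_\theta$, and $\pm(y(t')-y(t))\ge-o(y(t)+1/t)$ for all $t'\in[t,t_1]$.
\end{lem}

\begin{pr}{Lemma~\ref{lem;exit}}
We work on $t\le t'\le\min\{t+T_\theta,t_1\}$. There $\mu(t')=\mu(t)+O(t^{-3/2+})$, by \eqref{speed} and Lemma~\ref{lem;tail}. Let
\[
X(t'):=\frac1{k_1}\Big(Y(t')-\int_t^{t'}\er_1\Big)=(1+o(1))y(t')+O(t^{-13/12+}).
\]
Since $\mu_*$ is increasing and concave near $0$, we have $\mu_*(X_+)=(1+o(1))\mu_*(y)+o(1/t)$. By \eqref{modY},
\[
k_1X'=8\big(\mu_*(X_+)-\mu(t)\big)+o\big(\mu_*(X_+)+1/t\big).
\]
As long as $\pm(X-X(t))\ge0$, we have $\pm(\mu_*(X_+)-\mu(t))\ge\frac\theta2(|\mu(t)|+1/t)$, and so
\[
\pm X'\ge c_\theta\big(X_+\log t+|\mu(t)|+1/t\big),
\]
where $c_\theta>0$ does not depend on $T_\theta$. This inequality therefore holds on the whole interval, which gives the bound on $y(t')$ there.

Let $T_\theta:=1+1/c_\theta$ and suppose that $t_1\ge t+T_\theta$. With the sign $+$, we get $X(t+1)\ge c_\theta/(2t)$ and then $X(t+T_\theta)\ge c_\theta/2$. This contradicts \eqref{trap}. With the sign $-$, we have $X(t)\le o(|\mu(t)|+1/t)$, and so $X(t+1)\le-c_\theta/(2t)$. This contradicts $y\ge0$.
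\end{pr}

\begin{lem}\label{lem;morrey}
Assume in addition that $y\asymp\ep_*^2$. Then $\int_{B_r}u\ls r^2/\ep_*^2$ for all $r>0$, and $\|\N v\|_\infty\ls1/\ep_*$.
\end{lem}

\begin{pr}{Lemma~\ref{lem;morrey}}
By \eqref{g} and \eqref{weak}, $g=1/5+o(1)$ at $r=\ell/2$. Since $g$ is nondecreasing, \eqref{drift} and \eqref{drift2} give $-r\pt_rv\le2$ for $r\le\ell/2$. The function $m(t,r):=\int_{B_r}u$ solves
\[
\pt_tm=\pt_r^2m-\Big(\frac3r+\pt_rv\Big)\pt_rm .
\]
As $\ep_*$ decreases, $Cr^2/\ep_*^2$ is a supersolution for $r\le\ell/2$. For large $C$, it exceeds $m$ for $r\ge\ell/2$ and at the time $t_0$, which in (a) is any fixed large time. The comparison principle gives the first bound.

By symmetry, $\int_{B_\rho(x)}u\ls\rho^2/\ep_*^2$ for all $x$. Hence $\|G_\tau*u\|_\infty\ls\min\{\tau^{-1}\ep_*^{-2},\tau^{-2}\}$, and \eqref{duh} gives the second bound.
\end{pr}

\subsection{Proofs of the main theorems}

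\begin{pr}{Theorem~\ref{thm;class}}
By Propositions~\ref{LWP} and~\ref{prop;alt}, it remains to prove (G) in situation (a), where $M>M_c$. Since $t_1=\infty$, Lemma~\ref{lem;exit} gives
\begin{equation}\label{ridge}
\mu_*(y)=\mu+o(|\mu|+1/t).
\end{equation}
In particular $\mu\ge-o(1/t)$. By \eqref{split}, $\int\bar u\psi\ge c/t$, so $p\ge c/t$ by \eqref{pmu}. Dividing \eqref{modp} by $p^2$ and integrating from a fixed large time $t_2$, we get
\begin{equation}\label{invp}
\frac1{p(t)}=\frac1{p(t_2)}+c_2\int_{t_2}^t\frac{y^2}{p^2}+O(t^{11/12+}).
\end{equation}

By \eqref{ridge}, $\mu_*(y)\ls p$. As $y\ls t^{-1+\sigma}$, this gives $y\ls p/\log t$, and \eqref{invp} yields $p\ge c(\log t)^2/t$. It follows from \eqref{pmu} and \eqref{ridge} that $p\sim\mu\sim\mu_*(y)$. Hence $y\ge1/t$ and $y\asymp p/\log t$. Using \eqref{invp} again, $p\asymp(\log t)^2/t$. Therefore $\log(1/y)\sim\log t$ and $y/p\sim1/(c_1\log t)$. A last use of \eqref{invp} gives
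\[
p\sim\frac{c_1^2}{c_2}\frac{(\log t)^2}t,\qquad y\sim\frac{c_1}{c_2}\frac{\log t}t=\ep_*^2 .
\]

Let $\ep=\ep_*(t)$. By Lemma~\ref{lem;morrey}, the functions $(\tau,x)\mapsto\ep^4u(t+\ep^2\tau,\ep x)$, $-1\le\tau\le0$, have bounded mass and solve equations with uniformly bounded drifts. So $\ep^4u(t,\ep\,\cdot)$ is uniformly bounded and uniformly H\"older continuous. By \eqref{weak} it converges to $U_1$ in distributions, hence locally uniformly. By Lemma~\ref{lem;point} it is $O(|x|^{-3})$ for $|x|\ge1$, so the convergence is uniform on $\R^4$. Since $\mu\to0$, Scheff\'e's lemma gives $\|f-U_\ep\|_1\to0$. Together with \eqref{split}, this proves (G).
\end{pr}

\begin{pr}{Theorem~\ref{thm;exist}}
All the data below are well prepared.

\smallskip\noindent\textbf{Case (B).}
Take $u_0=M\om U_\ep/\|\om U_\ep\|_1$. As $\ep\to0$, the quantity \eqref{size} and the second moment remain bounded, while
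\[
\F(0)=\int u_0\log u_0-\frac12\int u_0K*u_0=-4M\Big(\frac M{M_c}-1\Big)\log\frac1\ep+O(1).
\]
For small $\ep$, Proposition~\ref{prop;F} with $t_1=0$ forces $T\le1$.

\smallskip\noindent\textbf{Case (D).}
Take $u_0=MG_\tau$ with $\tau$ large, so that $\|u_0\|_2$ is small. By \eqref{rad} and \eqref{duh}, $\|r\N v(t)\|_\infty\ls\sup_{t'\le t}\|u(t')\|_2$. By \eqref{L2} and continuity, $\|u\|_2$ is nonincreasing. Hence $T=\infty$ and $m_\infty=0$.

\smallskip\noindent\textbf{Case (G).}
Take the data \eqref{data} with $t_0$ large. As long as $p>0$, set
\[
\varrho(t):=\frac{c_1y(t)\log t}{p(t)}.
\]
At time $t_0$ we have $p\sim\mu\sim\mu_0$ and $\varrho=\vartheta+o(1)$.

\smallskip\noindent\textbf{Step 1: the solution remains trapped while $1/3\le\varrho\le3$.}
Suppose that the solution is trapped on $[t_0,t_1]$, with $p\ge1/t$ and $1/3\le\varrho\le3$ there. Then \eqref{invp} holds with $t_2=t_0$, and gives
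\begin{equation}\label{boot}
p\asymp\frac{(\log t)^2}t,\qquad y\asymp\ep_*^2,\qquad I+|\mu|+S\ls\frac{(\log t)^2}t .
\end{equation}
In particular, Lemma~\ref{lem;morrey} applies. With \eqref{mean}, it gives $|\iint f(x)f(x')\log|x-x'||\ls\log t$.

The sharp logarithmic Hardy--Littlewood--Sobolev inequality \cite{Be,CL} states that, among nonnegative functions of mass $M_f$ with a finite logarithmic moment,
\[
\int f\log f+\frac4{M_f}\iint f(x)f(x')\log|x-x'|
\]
is minimized by $(M_f/M_c)U_1$. Hence $\Hc(f)\ge\Hc(U_1)-C|\mu|\log t$, and \eqref{EH} gives
\begin{equation}\label{low}
\E(t)\ge E_*-C(\log t)^3/t .
\end{equation}
A direct computation from \eqref{data} gives $\E(t_0)\le E_*+C(\log t_0)^3/t_0$.

Let $t\in[t_0,t_1]$. Put $t'=t_0$ if $t\le2t_0$. Otherwise, choose $t'\in[t/2,t]$ with $\eta(t')^2\ls t^{-2+\sigma}$ and apply Lemma~\ref{lem;rigid} at $t'$. In both cases,
\[
|\E(t')-E_*|+\Theta(t')\ls t^{-1+3\sigma/4}.
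\]
Lemma~\ref{lem;trans} on dyadic intervals and \eqref{boot} give $\int_{t'}^{t_1}Q(\tau)\log\tau\,d\tau\ls(\log t)^3/t$. By Lemma~\ref{lem;E}, \eqref{low} and Lemma~\ref{lem;z},
\[
\Theta(t)+\int_t^{t_1}\eta^2\ls t^{-1+3\sigma/4}.
\]
For large $t_0$, both \eqref{trap} and $p\ge1/t$ thus hold with a margin of a factor $2$. By Lemma~\ref{lem;morrey}, $\N v$ cannot blow up in finite time. By continuity, as long as $1/3\le\varrho\le3$, the solution exists, is trapped, and satisfies \eqref{boot}.

\smallskip\noindent\textbf{Step 2: the choice of $\vartheta$.}
Consider the following subsets of $[1/4,4]$:
\begin{align*}
\mathcal A_+&:=\{\vartheta:\ \text{for some }t\ge t_0,\ \varrho(t)>3\text{ and }\varrho>1/3\text{ on }[t_0,t]\},\\
\mathcal A_-&:=\{\vartheta:\ \text{for some }t\ge t_0,\ \varrho(t)<1/3\text{ and }\varrho<3\text{ on }[t_0,t]\}.
\end{align*}
It is understood that the solution exists and $p>0$ on $[t_0,t]$. These sets are disjoint, and they are relatively open by continuous dependence. Moreover $4\in\mathcal A_+$ and $1/4\in\mathcal A_-$. So some $\vartheta$ belongs to neither. For this value, $1/3\le\varrho(t_0)\le3$.

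Suppose that the largest interval starting at $t_0$ on which $1/3\le\varrho\le3$ is bounded. By Step~1 it is a closed interval $[t_0,t_1]$, and the solution extends beyond $t_1$. Let $t\le t_1$ be the first time at which $\varrho\in\{1/3,3\}$. By \eqref{boot} and \eqref{pmu}, $\mu\sim p$ and $\mu_*(y)\sim\varrho p$. Hence Lemma~\ref{lem;exit} applies at time $t$ with $\theta=1/2$. In particular $t_1<t+T_{1/2}$, so $p=(1+o(1))p(t)$ on $[t,t_1]$.

If $\varrho(t)=3$, the lemma gives $\varrho\ge3-o(1)$ on $[t,t_1]$. Then $\varrho$ exceeds $3$ at times arbitrarily close to $t_1$, and $\vartheta\in\mathcal A_+$. If $\varrho(t)=1/3$, we find in the same way that $\vartheta\in\mathcal A_-$. Both conclusions contradict the choice of $\vartheta$.

The solution is therefore global and trapped, so $m_\infty=M_c$. After a shift of time, Theorem~\ref{thm;class} shows that it satisfies (G).
\end{pr}

\begin{thebibliography}{99}
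\bibitem{Be} W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality, Ann. of Math. 138 (1993), 213--242.
\bibitem{BC} F. Buseghin and C. Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller--Segel system, arXiv:2606.20870; Determination of the long-time dynamics for the 2D Keller--Segel equation at critical mass, arXiv:2606.20866.
\bibitem{CC} V. Calvez and L. Corrias, The parabolic-parabolic Keller--Segel model in $\R^2$, Commun. Math. Sci. 6 (2008), 417--447.
\bibitem{CL} E. Carlen and M. Loss, Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$, Geom. Funct. Anal. 2 (1992), 90--104.
\bibitem{DDDMW} J. D\'avila, M. del Pino, J. Dolbeault, M. Musso and J. Wei, Existence and stability of infinite time blow-up in the Keller--Segel system, arXiv:1911.12417.
\bibitem{FS17} K. Fujie and T. Senba, Application of an Adams type inequality to a two-chemical substances chemotaxis system, J. Differential Equations 263 (2017), 88--148.
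\bibitem{FS19} K. Fujie and T. Senba, Blowup of solutions to a two-chemical substances chemotaxis system in the critical dimension, J. Differential Equations 266 (2019), 942--976.
\bibitem{GM} T.-E. Ghoul and N. Masmoudi, Minimal mass blowup solutions for the Patlak--Keller--Segel equation, Comm. Pure Appl. Math. 71 (2018), 1957--2015.
\bibitem{Ho} T. Hosono, Boundedness of radial solutions to the parabolic-parabolic Keller--Segel system on the plane with subcritical mass, arXiv:2610.28230.
\bibitem{HL} T. Hosono and Ph. Lauren\c{c}ot, Global existence and boundedness of solutions to a fully parabolic chemotaxis system with indirect signal production in $\R^4$, J. Differential Equations 416 (2025), 2085--2133; arXiv:2404.01724.
\bibitem{HO} T. Hosono and T. Ogawa, Global existence of solutions to the 4D attraction-repulsion chemotaxis system and applications of Brezis--Merle inequality, Nonlinearity 36 (2023), 5860--5883.
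\bibitem{KS} E. F. Keller and L. A. Segel, Initiation of slime mold aggregation viewed as an instability, J. Theoret. Biol. 26 (1970), 399--415.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{Li} C.-S. Lin, A classification of solutions of a conformally invariant fourth order equation in $\R^n$, Comment. Math. Helv. 73 (1998), 206--231.
\bibitem{MLL25} X. Mao, M. Liu and Y. Li, Finite-time blowup in a fully parabolic chemotaxis model involving indirect signal production, arXiv:2503.12439.
\bibitem{MLL26} X. Mao, M. Liu and Y. Li, Logarithmic energy--dissipation estimates for radial chemotaxis systems in critical dimensions, arXiv:2611.37285.
\bibitem{Mi} N. Mizoguchi, Finite-time blowup in Cauchy problem of parabolic-parabolic chemotaxis system, J. Math. Pures Appl. 136 (2020), 203--238.
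\bibitem{MW} N. Mizoguchi and M. Winkler, Blow-up in the two-dimensional parabolic Keller--Segel system, preprint.
\bibitem{NSU} T. Nagai, R. Syukuinn and M. Umesako, Decay properties and asymptotic profiles of bounded solutions to a parabolic system of chemotaxis in $\R^n$, Funkcial. Ekvac. 46 (2003), 383--407.
\end{thebibliography}
\end{document}
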